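\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ip}[1]{\langle#1\rangle}

\title{The Korteweg--de Vries equation with white noise data is mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Korteweg--de Vries equation on the real line with white noise as initial data. We prove that the periodic solutions converge as the period $\Lambda$ tends to infinity, uniformly for times up to a power of $\Lambda$ larger than $\frac12$. We deduce that the limiting flow is mixing of all orders, with polynomial decay of local correlations, and that white noise returns to equilibrium after an arbitrary $L^2$ perturbation. The proofs rest on the Miura map, commuting flows and the Galilean symmetry.
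\end{abstract}

\maketitle

\section{Introduction and statement of result}

Our subject is the \emph{Korteweg--de Vries} (KdV) equation
\begin{equation}\label{KdV}
u_t+u_{xxx}-6uu_x=0,\qquad u(0)=u_0,
\end{equation}
on the real line, when $u_0$ is \emph{white noise}: the centred Gaussian random distribution with $\EE\ip{u_0,\varphi}^2=\|\varphi\|_{L^2}^2$. We write $\PP$ for its law on $\mathcal S'(\RR)$. Almost surely $u_0$ belongs to $H^{-1}_{\rm loc}$, is not a function, and does not decay.

We first recall what is known at this regularity. Buckmaster and Koch \cite{BK} combined the Miura map with the Galilean symmetry to obtain a priori bounds, weak solutions and asymptotic stability of solitons in $H^{-1}(\RR)$. Well-posedness in $H^{-1}$ is due to Kappeler and Topalov \cite{KT} on the circle and to Killip and Vi\c san \cite{KV} on the line, and multisolitons are orbitally stable in this space \cite{KV2}. Quastel and Valk\'o \cite{QV} proved that the flow on the circle preserves white noise; see also \cite{Oh}. Killip, Murphy and Vi\c san \cite{KMV} constructed solutions with white noise data on the line and proved invariance of $\PP$.

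Invariance leads to the question of long time behaviour: do time averages agree with ensemble averages, and does a disturbance of the equilibrium die out? On the circle the answer is no, since every solution is almost periodic \cite{KT}. On the line the conserved quantities are infinite and no longer stand in the way. Ergodicity has been established for rather few infinite Hamiltonian systems. Among them are the ideal gas \cite{VS}, hard rods \cite{AGL}, harmonic crystals \cite{LL} and the sinh-Gordon equation \cite{McK}. There are also results for discrete time analogues of KdV \cite{CS}, and Aggarwal \cite{Ag} has determined the velocities of quasiparticles in the Toda lattice at equilibrium. We know of no ergodicity result for \eqref{KdV}. Here we answer both questions affirmatively.

Let $\tau_au=u(\cdot+a)$. For a white noise $u$, let $u^\Lambda$ be the $\Lambda$-periodic extension of its restriction to $[-\Lambda/2,\Lambda/2)$. A random distribution with the law of $u^\Lambda$ is a \emph{periodic white noise}. We use two known facts about the periodic problem. For every period, the solution map extends from smooth functions to a jointly continuous flow $S(t)$ on $H^{-1}(\RR/\Lambda\ZZ)$ \cite{KT,KV}. This flow preserves the law of periodic white noise with its mean removed \cite{QV,KMV}. By the Galilean symmetry
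\begin{equation}\label{gal}
S(t)(u+c)=c+\tau_{6ct}S(t)u,\qquad c\in\RR,
\end{equation}
it then preserves periodic white noise itself.

To give a meaning to the nonlinearity we put
\begin{equation}\label{zdef}
z_{\lambda,\pm}(x)=\int_0^\infty e^{-2\lambda s}u(x\pm s)\,ds,\qquad Q_\lambda(u)=2\lambda^2(z_{\lambda,+}^2+z_{\lambda,-}^2).
\end{equation}
Thus $Q_\lambda(u)$ is the average of the squares of the two mollifications $2\lambda z_{\lambda,\pm}$ of $u$. Our results are the following.

\begin{thm}[Infinite period limit for long times]\label{limit}
There are measurable maps $\Phi_t:\mathcal S'(\RR)\to\mathcal S'(\RR)$, $t\in\RR$, preserving $\PP$, such that for $\varphi\in C_0^\infty([-R,R])$ and $\Lambda\ge1$
\begin{equation}\label{rate}
\EE\big|\ip{\Phi_tu_0-S(t)u_0^\Lambda,\varphi}\big|\le C_R\|\varphi\|_{C^3}\Lambda^{-1/592}\quad\text{for}\quad|t|\le\Lambda^{75/148}.
\end{equation}
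For all $s,t,a$ we have $\Phi_{t+s}=\Phi_t\Phi_s$ and $\Phi_t\tau_a=\tau_a\Phi_t$ almost surely. The process $u(t)=\Phi_tu_0$ is continuous in probability and solves \eqref{KdV} in the sense that, in $L^1(\PP)$,
\begin{equation}\label{weak}
\ip{u(t)-u_0,\varphi}=\int_0^t\ip{u(s),\varphi'''}\,ds-3\lim_{\lambda\to\infty}\int_0^t\ip{Q_\lambda(u(s)),\varphi'}\,ds.
\end{equation}
\end{thm}

\begin{rem}
The construction in \cite{KMV} first lets the period tend to infinity for an approximating equation, and then removes the approximation. We do not use it, and we do not prove that the two constructions agree. All our statements concern the limit of the periodic KdV solutions themselves.
\end{rem}

A \emph{local observable} is a bounded Lipschitz function of finitely many pairings $\ip{u,\varphi_i}$ with $\varphi_i\in C_0^\infty(\RR)$.

\begin{thm}[Mixing]\label{mixing}
The flow $\Phi_t$ is mixing of all orders: for bounded measurable $F_0,\dots,F_n$,
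\begin{equation}\label{multi}
\EE\prod_{i=0}^nF_i(\Phi_{t_i}u_0)\longrightarrow\prod_{i=0}^n\EE F_i(u_0)\quad\text{as}\quad\min_{i\ne j}|t_i-t_j|\to\infty.
\end{equation}
For local observables $F,G$ we have
\begin{equation}\label{decay}
\sup_{a\in\RR}\big|\operatorname{Cov}\big(F(u_0),G(\tau_a\Phi_tu_0)\big)\big|\le C_{F,G}(1+|t|)^{-1/300}.
\end{equation}
\end{thm}

\begin{cor}[Ergodicity and return to equilibrium]\label{return}
Let $F$ be bounded and measurable. For a jointly measurable version of the process, almost surely
\[
\lim_{t\to\infty}\frac1t\int_0^tF(\Phi_su_0)\,ds=\EE F(u_0).
\]
If the law of $v_0$ is absolutely continuous with respect to $\PP$, then $\EE F(\Phi_tv_0)\to\EE F(u_0)$ as $|t|\to\infty$. This applies to $v_0=u_0+f$ for every $f\in L^2(\RR)$.
\end{cor}

\begin{rem}
In particular $f$ may be a soliton or multisoliton of any size. White noise with any other variance or constant mean reduces to our case by scaling and \eqref{gal}. We do not expect the exponents to be optimal; what matters is that $\frac{75}{148}>\frac12$.
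\end{rem}

Let us explain the role of $\frac12$. The mean of a periodic white noise is a Gaussian of size $\Lambda^{-1/2}$, independent of the remaining modes. It is too small to be seen locally. By \eqref{gal}, however, it displaces the solution by a random distance of size $t\Lambda^{-1/2}$. For $t\gg\Lambda^{1/2}$ the spatial independence of white noise therefore turns into independence in time. This is in the spirit of the Mermin--Wagner argument \cite{MW}, and it uses the same shift of the data by a constant as \cite{BK}, for a different purpose. It says something about the line only if the periodic problem is still a good approximation at such times.

The difficulty is that KdV has no finite speed of propagation. Following \cite{KV}, we compare it with a commuting flow which is accurate below a frequency $\kappa$ and propagates with speed $O(\kappa^2)$. We need $\kappa^2t\ll\Lambda\ll t^2$, so the error per unit time must be $o(\kappa^{-2})$. A direct comparison is not accurate enough, because the high frequencies push the low ones back and forth. We remove this effect by measuring position with a conserved density.

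The densities come from the two \emph{Miura maps} $m\mapsto\mp m'+m^2$. Given $u$ and a large $\lambda$, we solve
\begin{equation}\label{miura}
\mp m_\pm'+m_\pm^2=u+\lambda^2
\end{equation}
and set
\begin{equation}\label{sigma}
\sigma_\lambda=\frac{m_++m_-}{2\lambda},\qquad w_\lambda=\frac1{\sigma_\lambda}.
\end{equation}
Then $w_\lambda/2\lambda$ is the diagonal Green's function of $H_u=-\partial_x^2+u$ at energy $-\lambda^2$, the basic object of \cite{KV,KMV}. Our change of variable $dy\propto\sigma_\mu\,dx$ is a form of the classical Liouville transformation.

Section \ref{secmiura} estimates \eqref{miura} for typical noise, and Section \ref{secflow} compares KdV with the commuting flow. Theorem \ref{limit} is proved in Section \ref{seclimit} and the remaining results in Section \ref{secmix}. Two appendices contain facts about the periodic problem.

\section{Inverting the Miura map on white noise}\label{secmiura}

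Let $\Lambda$ be large and define
\begin{equation}\label{par}
\begin{gathered}
N=\Lambda^{1/148},\qquad M=\log N,\qquad T=N^{75},\qquad\ell=N^{63},\\
\nu=N^{1/3},\qquad\mu=N^{16},\qquad\kappa=N^{36},\qquad\kappa_j=j\kappa\quad(j=1,2,3).
\end{gathered}
\end{equation}
In this section, the next one and the appendices, periodic distributions have a period $\Lambda'\in[\Lambda,2\Lambda]$, and $\TT=\RR/\Lambda'\ZZ$. The test function $\varphi$ is supported in $[-R,R]$ and $\|\varphi\|_{C^3}\le1$. Constants, including those implicit in $\lesssim$ and $O(\cdot)$, depend at most on $R$. A quantity is \emph{negligible} if it is $O_k(N^{-k})$ for every $k$.

Let $\GG(M')$ be the set of distributions $u=W'$ on $\RR$ such that $W$ is continuous and
\[
|W(x)-W(x')|\le M'\big(|x-x'|+\kappa^{-1}\big)^{1/2}\quad\text{for }|x-x'|\le1.
\]
We write $\GG=\GG(M)$. Integration by parts and a partition of unity give
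\begin{equation}\label{pair}
|\ip{u,\Theta}|\lesssim M|I|\,\|\Theta\|_{C^1}
\end{equation}
if $u\in\GG$ and $\Theta$ is supported in an interval $I$ of length $|I|\ge1$.

\begin{lem}\label{good}
A periodic white noise lies outside $\GG$ with negligible probability.
\end{lem}
\begin{proof}
On each unit interval the primitive $W$ is a Brownian motion. Cover a period by a grid of mesh $\kappa^{-1}$. The increments of $W$ between grid points and its oscillations on the cells have Gaussian tails. A union bound gives the estimate $N^Ce^{-cM^2}$.
\end{proof}

Put $h_\lambda=(z_{\lambda,+}+z_{\lambda,-})/4\lambda$. Then
\begin{equation}\label{heq}
h_\lambda'=\tfrac12(z_{\lambda,+}-z_{\lambda,-}),\qquad4\lambda^2h_\lambda=u+h_\lambda''.
\end{equation}

\begin{lem}\label{ricc}
Let $u\in\GG(2M)$ and $M/2\le\lambda\le3\kappa$. Then \eqref{miura} has continuous solutions $m_\pm=\lambda+r_{\lambda,\pm}$, which commute with translations of $u$, such that
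\begin{gather}
|z_{\lambda,\pm}|+|r_{\lambda,\pm}|\lesssim M\lambda^{-1/2},\qquad|r_{\lambda,\pm}-z_{\lambda,\pm}|\lesssim M^2\lambda^{-2},\label{r1}\\
\sigma_\lambda=1+2h_\lambda+O(M^2\lambda^{-3}),\qquad w_\lambda=1-2h_\lambda+O(M^2\lambda^{-3}),\label{r2}\\
\lambda|h_\lambda|+|h_\lambda'|+|\sigma_\lambda'|\lesssim M\lambda^{-1/2},\qquad|\sigma_\lambda''+2u\sigma_\lambda|\lesssim M\lambda^{1/2}.\label{r3}
\end{gather}
If $\tilde u=\tilde W'\in\GG(2M)$, $x_0\in\RR$ and $0<\theta\le\lambda$, then
\begin{equation}\label{lip}
\sup_xe^{-\theta|x-x_0|}\big(|z_{\lambda,\pm}-\tilde z_{\lambda,\pm}|+|r_{\lambda,\pm}-\tilde r_{\lambda,\pm}|\big)\lesssim\sup_xe^{-\theta|x-x_0|}|W-\tilde W|.
\end{equation}
\end{lem}
\begin{proof}
We drop the index $\lambda$. The formula
\[
z_\pm(x)=\pm2\lambda\int_0^\infty e^{-2\lambda s}\big(W(x\pm s)-W(x)\big)\,ds
\]
gives \eqref{r1} and \eqref{lip} for $z_\pm$. Equation \eqref{miura} reads $\mp r_\pm'+2\lambda r_\pm+r_\pm^2=u$, and for bounded $r_\pm$ this is equivalent to
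\[
r_\pm(x)=z_\pm(x)-\int_0^\infty e^{-2\lambda s}r_\pm(x\pm s)^2\,ds.
\]
Since $M\lambda^{-1/2}\ll\lambda$, the right side is a contraction on the ball $\|r\|_{L^\infty}\le\lambda/4$. On this ball it also has Lipschitz constant at most $\frac12$ in the weighted norm of \eqref{lip}. This proves \eqref{r1} and \eqref{lip}, and \eqref{r2} follows from $\sigma=1+(r_++r_-)/2\lambda$. Finally \eqref{miura} gives $\sigma'=(r_+-r_-)\sigma$ and
\begin{equation}\label{sig2}
\sigma''+2u\sigma=\sigma\big((r_+-r_-)^2+2\lambda(r_++r_-)+r_+^2+r_-^2\big).
\end{equation}
Together with \eqref{heq} these identities imply \eqref{r3}.
\end{proof}

From now on $h_j=h_{\kappa_j}$ and $w_j=w_{\kappa_j}$. The next lemma shows that $h_j''$ is small when tested against the densities.

\begin{lem}\label{parts}
Let $u\in\GG$ and $k\in\{2,4\}$. Suppose that $\Theta\in C^1$ satisfies $\Theta''=-ku\Theta+\Theta_1$, where $|\Theta|+|\Theta'|\lesssim1$ and $|\Theta_1|\lesssim M\mu^{1/2}$. Then $\Theta h_j''=A_j+B_j'$ with
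\begin{align*}
A_j&=\Theta_1h_j-k\Theta\big(4\kappa_j^2h_j^2+(h_j')^2\big)-k\Theta'h_jh_j'=O(M^2\kappa^{-1}),\\
B_j&=\Theta h_j'-\Theta'h_j+k\Theta h_jh_j'=O(M\kappa^{-1/2}).
\end{align*}
\end{lem}
\begin{proof}
Write $\Theta h_j''=(\Theta h_j'-\Theta'h_j)'+\Theta''h_j$. By \eqref{heq},
\[
uh_j=4\kappa_j^2h_j^2+(h_j')^2-(h_jh_j')'.
\]
This gives the identity, and the bounds follow from \eqref{r3}. All products are defined because $u\in H^{-1}_{\rm loc}$ and $\Theta,h_j\in C^1$.
\end{proof}

We call a measurable function $A(x;u)$ of $x\in\RR$ and $u\in\GG$ a \emph{local field} if $A(x+a;u)=A(x;\tau_au)$ and
\[
|A(x;u)-A(x;\tilde u)|\le N^Ce^{-\mu d/2}\quad\text{whenever }u=\tilde u\text{ on }(x-d,x+d).
\]
By \eqref{lip}, any function of the values $r_{\lambda,\pm}(x)$ and $z_{\lambda,\pm}(x)$, $\lambda\in\{\mu,\kappa_1,\kappa_2,\kappa_3\}$, with Lipschitz constant at most $N^C$ is a local field.

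\begin{lem}\label{conc}
Let $A$ be a local field with $|A|\le A_\infty$. There is a number $\bar A$, independent of the period and with $|\bar A|\le A_\infty$, such that for periodic white noise and every $\zeta$ supported in $[-\ell,\ell]$ with $|\zeta|\le1$,
\[
\EE\,1_\GG\Big|\int\zeta\,(A-\bar A)\,dx\Big|\lesssim A_\infty M\mu^{-1/2}\|\zeta\|_{L^2}+\text{negligible}.
\]
\end{lem}
\begin{proof}
Let $d=M^2/\mu$. Let $u^{(x)}$ be the restriction of $u$ to $[x-d,x+d]$, so that its primitive is constant on either side of this interval. Put $A^0(x)=A(x;u^{(x)})$ if $u^{(x)}\in\GG$, and $A^0(x)=0$ otherwise. If $u\in\GG$ then $u^{(x)}\in\GG$ for all $x$, and $A-A^0$ is negligible.

The law of $A^0(x)$ depends neither on $x$ nor on the period; let $\bar A$ be its mean. For $x,x'\in[-\ell,\ell]$ with $|x-x'|>2d$, the variables $A^0(x)$ and $A^0(x')$ are independent. Hence the variance of $\int\zeta A^0$ is $O(A_\infty^2d\|\zeta\|_{L^2}^2)$.
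\end{proof}

We apply this to $A=\sigma_\mu-1$, with $A_\infty\lesssim M\mu^{-3/2}$, and write $\bar\sigma=1+\bar A$.

\section{The Korteweg--de Vries equation close to a commuting flow}\label{secflow}

Let $(c_1,c_2,c_3)=(\frac1{24},-\frac{16}{15},\frac{81}{40})$, so that
\begin{equation}\label{rich}
\sum_jc_j=1,\qquad\sum_jc_j\kappa_j^{-2}=\sum_jc_j\kappa_j^{-4}=0.
\end{equation}
For a constant $\alpha$ to be chosen below, consider
\begin{equation}\label{Kflow}
u_t=Vu_x+\partial_x\Gamma(u),\qquad V=\alpha+4\sum_jc_j\kappa_j^2,\quad\Gamma=8\sum_jc_j\kappa_j^4(w_j-1).
\end{equation}
This is a linear combination of a translation and three of the $H_\kappa$ flows of \cite{KV}. We study it on the open set
\[
\OO=\Big\{u\in H^{-1}(\TT):\ \inf\operatorname{spec}H_u>-M^2,\ \ \Big|\int_\TT u\Big|<M^2\Lambda'\Big\}.
\]
In Appendix \ref{appA} the functions $\sigma_\lambda$ and $w_\lambda$, $\lambda\ge2M$, are defined on all of $\OO$. We show there that they depend analytically on $u$ with values in $H^1(\TT)$, and that
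\begin{equation}\label{crude}
\|u\|_{H^{-1}(\TT)}+\|\sigma_\lambda\|_{H^1(\TT)}+\|w_\lambda\|_{H^1(\TT)}\le N^C\quad\text{for }u\in\OO,\ 2M\le\lambda\le3\kappa.
\end{equation}
Periodic elements of $\GG(2M)$ belong to $\OO$, and for them the two definitions of $\sigma_\lambda$ agree. The following is proved in Appendix \ref{appB}.

\begin{prop}\label{Kprop}
Equation \eqref{Kflow} generates a continuous flow $K(t)$, $t\in\RR$, on $\OO$. Both $K(t)$ and $S(t)$ map $\OO$ onto itself and preserve the restriction to $\OO$ of the law of periodic white noise. If $u\in\OO$ is smooth and $\lambda\in\{\nu,\mu\}$, then along the path $u_s=S(s)K(t-s)u$ we have $\partial_s\sigma_\lambda=(\beta_\lambda\sigma_\lambda)'$, where
\begin{equation}\label{beta}
\beta_\lambda=2u_s-\alpha+4\sum_jc_j\frac{\kappa_j^4(w_j-1)+\lambda^4}{\kappa_j^2-\lambda^2}.
\end{equation}
\end{prop}

The roughest term in \eqref{beta} does not depend on $\lambda$. In a coordinate transported with velocity $\beta_\mu$, the density $\sigma_\nu$ therefore feels only the much smaller difference $\beta_\mu-\beta_\nu$. To fix the origin of this coordinate we average over a long window. Let $\chi\in C_0^\infty((-1,1))$ be even and non-negative with integral one, let $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$, and for $u\in\OO$ define
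\begin{equation}\label{ydef}
y(x)=\frac1{\bar\sigma}\int\chi_\ell(x')\int_{x'}^x\sigma_\mu(x'')\,dx''\,dx',\qquad J=\frac1{\bar\sigma}\ip{\beta_\mu,\chi_\ell\sigma_\mu}.
\end{equation}
Then $y'=\sigma_\mu/\bar\sigma$, and along the path in Proposition \ref{Kprop}
\begin{equation}\label{ydot}
\partial_sy=\beta_\mu y'-J.
\end{equation}
We choose $\alpha$ so that $J$ has essentially no mean.

\begin{lem}\label{drift}
There is an $\alpha=O(M^2\kappa^{-1})$, independent of the period, such that $\EE\,1_\GG|J|\lesssim M^3N^{-75-1/2}$ for periodic white noise.
\end{lem}
\begin{proof}
Let $u\in\GG$ and $p_j=\kappa_j^2/(\kappa_j^2-\mu^2)$. By \eqref{heq},
\[
\beta_\mu+\alpha=\varepsilon_1u+\varepsilon_2-2\sum_jc_jp_jh_j''+4\sum_jc_jp_j\kappa_j^2(w_j-1+2h_j),
\]
where, by \eqref{rich},
\[
\varepsilon_1=2-2\sum_jc_jp_j=O(\mu^6\kappa^{-6}),\qquad\varepsilon_2=4\sum_j\frac{c_j\mu^4}{\kappa_j^2-\mu^2}=O(\mu^8\kappa^{-6}).
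\]
The last sum in the formula for $\beta_\mu+\alpha$ is $O(M^2\kappa^{-1})$ by \eqref{r2}. We multiply by $\sigma_\mu$ and apply Lemma \ref{parts} with $\Theta=\sigma_\mu$ and $k=2$. This gives
\[
\sigma_\mu(\beta_\mu+\alpha)=A+B'+(\varepsilon_1u+\varepsilon_2)\sigma_\mu,\qquad|A|\lesssim M^2\kappa^{-1},\quad|B|\lesssim M\kappa^{-1/2}.
\]
Here $A$ does not depend on $\alpha$, and it is a local field by its explicit form and \eqref{sig2}. Set $\alpha=\bar A/\bar\sigma$. Using \eqref{pair} we find
\begin{multline*}
\bar\sigma J=\int\chi_\ell(A-\bar A)-\alpha\int\chi_\ell(\sigma_\mu-\bar\sigma)\\
+O\big(M\kappa^{-1/2}\ell^{-1}+M\mu^6\kappa^{-6}+\mu^8\kappa^{-6}\big).
\end{multline*}
The error is $O(MN^{-81})$. By Lemma \ref{conc} the first two terms contribute $O(M^3\kappa^{-1}(\mu\ell)^{-1/2})$ to the expectation, and $\kappa(\mu\ell)^{1/2}=N^{75+1/2}$.
\end{proof}

We fix this $\alpha$ and come to the main estimate.

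\begin{prop}\label{close}
For periodic white noise $u$ and $|t|\le T$,
\[
\EE\,1_\OO\big|\ip{S(t)u-K(t)u,\varphi}\big|\lesssim M^4N^{-1/3}.
\]
\end{prop}
\begin{proof}
We replace $\ip{u,\varphi}$ by
\[
Y(u)=2\nu^2\int\varphi(y)\,(\sigma_\nu-y')\,dx,
\]
and show first that the two are close, and then that $Y$ moves slowly along the path from $K(t)u$ to $S(t)u$.

\emph{Step 1: $Y$ is close to $\ip{u,\varphi}$.} Let $u\in\GG$. Then $y'=1+O(M\mu^{-3/2})$ and $y''=O(M\mu^{-1/2})$. Thus $\varphi(y)$ is bounded in $C^2$ and supported in an interval of bounded length. By \eqref{r2} and \eqref{heq},
\[
2\nu^2(\sigma_\nu-y')=u+h_\nu''+O(M^2\nu^{-1}).
\]
Integrating by parts twice in the term with $h_\nu''$, we obtain
\begin{equation}\label{Yapprox}
Y(u)=\ip{u,\varphi(y)}+O(M^2\nu^{-1}).
\end{equation}
The same holds with $\varphi'$ in place of $\varphi$. By \eqref{pair},
\[
|\ip{u,\varphi(y)-\varphi}|\lesssim M\big(|y(0)|+M\mu^{-3/2}\big);
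\]
for $|y(0)|>1$ we simply estimate the two pairings separately.

Since $\chi$ is even, $\bar\sigma y(0)=\int\zeta\,(\sigma_\mu-\bar\sigma)$ for an odd function $\zeta$ with $|\zeta|\le1$, supported in $[-\ell,\ell]$. Lemma \ref{conc} yields
\[
\EE\,1_\GG|y(0)|\lesssim M^2\mu^{-2}\ell^{1/2}=M^2N^{-1/2}.
\]
On $\OO$ we have $N^{-C}\le y'\le N^C$ by \eqref{crude}, and hence $|Y|+|\ip{u,\varphi}|\le N^C$. By Lemma \ref{good} the set $\OO\setminus\GG$ makes a negligible contribution. Therefore
\begin{equation}\label{step1}
\EE\,1_\OO\big|Y(u)-\ip{u,\varphi}\big|\lesssim M^3N^{-1/3}.
\end{equation}

\emph{Step 2: the derivative of $Y$.} Note that $\int\varphi(y)y'\,dx$ is constant and that $\int\varphi'(y)y'\,dx=0$. For smooth $u\in\OO$, Proposition \ref{Kprop} and \eqref{ydot} give
\begin{equation}\label{ftc}
Y(S(t)u)-Y(K(t)u)=\int_0^tZ(u_s)\,ds,
\end{equation}
where, with $\Theta=\varphi'(y)y'\sigma_\nu$,
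\[
Z=2\nu^2\int\Theta\,(\beta_\mu-\beta_\nu)\,dx-J\cdot2\nu^2\int\varphi'(y)(\sigma_\nu-y')\,dx=:Z_1-Z_2.
\]
The distribution $u$ enters $Z$ directly only in $J$, where it is paired with the $H^1$ function $\chi_\ell\sigma_\mu$. Hence $Y$ and $Z$ are continuous on $\OO$, and $|Z|\le N^C$ there by \eqref{crude}. It follows by approximation that \eqref{ftc} holds for all $u\in\OO$.

\emph{Step 3: the size of $Z$.} Let $u\in\GG$. By \eqref{Yapprox} for $\varphi'$ and by \eqref{pair}, we have $|Z_2|\lesssim M|J|$. For $Z_1$, put
\[
q_j=\frac{\kappa_j^4}{(\kappa_j^2-\mu^2)(\kappa_j^2-\nu^2)}=1+\frac{\mu^2+\nu^2}{\kappa_j^2}+O(\mu^4\kappa^{-4}).
\]
From \eqref{beta} and \eqref{rich},
\[
\beta_\mu-\beta_\nu=4(\mu^2-\nu^2)\sum_jc_jq_j(w_j-1)+O(\mu^8\kappa^{-6}),
\]
and from \eqref{r2} and \eqref{heq},
\[
w_j-1=-\frac{u+h_j''}{2\kappa_j^2}+O(M^2\kappa^{-3}).
\]
We have $\sum_jc_jq_j\kappa_j^{-2}=O(\mu^4\kappa^{-6})$ by \eqref{rich}, and $|\ip{u,\Theta}|\lesssim M$ by \eqref{pair}. By \eqref{r3}, the compactly supported function $\Theta=\varphi'(y)\sigma_\mu\sigma_\nu/\bar\sigma$ satisfies the hypotheses of Lemma \ref{parts} with $k=4$. Consequently $|\ip{h_j'',\Theta}|\lesssim M^2\kappa^{-1}$. Altogether
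\[
|Z_1|\lesssim\nu^2\big(M^2\mu^2\kappa^{-3}+M\mu^6\kappa^{-6}+\mu^8\kappa^{-6}\big)\lesssim M^2N^{2/3-76}.
\]
Lemmas \ref{drift} and \ref{good} now give
\begin{equation}\label{step3}
\EE\,1_\OO|Z|\lesssim M^4N^{-75-1/3}.
\end{equation}

For every $s$ the map $u\mapsto u_s$ preserves the law of white noise restricted to $\OO$. We integrate \eqref{step3} in \eqref{ftc} and use \eqref{step1} at both ends of the path.
\end{proof}

The flow $K$ has an essentially finite speed of propagation. The argument is the weighted Gronwall estimate familiar from lattice systems \cite{MPPT}.

\begin{prop}\label{speed}
Let $u^1,u^2$ be periodic white noises on the same probability space, with possibly different periods in $[\Lambda,2\Lambda]$, which agree on $(-\Lambda/4,\Lambda/4)$. Outside an event of negligible probability, both lie in $\GG$ and
\[
|\ip{K(t)u^1-K(t)u^2,\varphi}|\le e^{-\Lambda}\quad\text{for }|t|\le T.
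\]
\end{prop}
\begin{proof}
Let $v^i(s)=\tau_{-Vs}K(s)u^i$. Choose primitives $W^i(0)$ of $u^i$ which agree on $(-\Lambda/4,\Lambda/4)$. Then
\[
W^i(s)=W^i(0)+\int_0^s\Gamma(v^i(s'))\,ds'
\]
is a primitive of $v^i(s)$, and the integrand is continuous in time with values in $L^\infty$.

By Lemma \ref{good} and invariance, outside an event of negligible probability $v^i(s)\in\GG$ for all $s\in\kappa^{-4}\ZZ$ with $|s|\le T$. On $\GG(2M)$ we have $|\Gamma|\lesssim M\kappa^{5/2}$. As long as $v^i$ stays in $\GG(2M)$, its primitive thus changes by $O(M\kappa^{-3/2})\ll M\kappa^{-1/2}$ in a time step $\kappa^{-4}$. A continuity argument shows that $v^i(s)\in\GG(2M)$ for all $|s|\le T$.

Let $D(s)=\sup_xe^{-\kappa|x|}|W^1(s)-W^2(s)|$. By \eqref{sigma} and \eqref{lip},
\[
\sup_xe^{-\kappa|x|}|\Gamma(v^1(s))-\Gamma(v^2(s))|\lesssim\kappa^3D(s).
\]
Since $D(0)\lesssim Me^{-\kappa\Lambda/8}$, Gronwall's inequality gives $D(t)\lesssim Me^{C\kappa^3T-\kappa\Lambda/8}$. In the moving frame the test function is supported in $|x|\le C\kappa^2T$, which costs another factor $e^{C\kappa^3T}$. Finally $\kappa^2T=\Lambda/N$.
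\end{proof}

\section{Existence of the flow on the line}\label{seclimit}

Let $u^1,u^2$ be as in Proposition \ref{speed}. Combining it with Proposition \ref{close}, we obtain
\begin{equation}\label{compare}
\EE\big|\ip{S(t)u^1-S(t)u^2,\varphi}\big|\lesssim N^{-1/4}=\Lambda^{-1/592}\quad\text{for }|t|\le\Lambda^{75/148}.
\end{equation}
On the exceptional event we have used the Cauchy--Schwarz inequality, as each $\ip{S(t)u^i,\varphi}$ is a Gaussian of bounded variance. For the same reason \eqref{compare} is trivial when $\Lambda$ is bounded.

\begin{proof}[Proof of Theorem \ref{limit}]
Let $v$ be a periodic white noise of any period $\Lambda''\ge\Lambda$. We apply \eqref{compare} to consecutive members of the chain $v^\Lambda,v^{2\Lambda},v^{4\Lambda},\dots,v$ and sum a geometric series:
\begin{equation}\label{chain}
\EE\big|\ip{S(t)v-S(t)v^\Lambda,\varphi}\big|\lesssim\Lambda^{-1/592}\quad\text{for }|t|\le\Lambda^{75/148}.
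\end{equation}
With $v=u_0^{\Lambda''}$ this shows that $\ip{S(t)u_0^\Lambda,\varphi}$ converges in $L^1(\PP)$, locally uniformly in $t$. The limits are linear in $\varphi$ and jointly Gaussian with the covariance of white noise. They therefore define a random distribution $\Phi_tu_0$ with law $\PP$. It satisfies \eqref{rate} and is continuous in probability.

If $|a|\le\Lambda/4$, then $\tau_a(u_0^\Lambda)$ and $(\tau_au_0)^\Lambda$ agree on $(-\Lambda/4,\Lambda/4)$. Hence \eqref{compare} and \eqref{rate} give
\begin{equation}\label{shift}
\EE\big|\ip{\Phi_t\tau_au_0-\tau_aS(t)u_0^\Lambda,\varphi}\big|\lesssim\Lambda^{-1/592}\quad\text{for }|t|\le\Lambda^{75/148}.
\end{equation}
Letting $\Lambda\to\infty$ we find $\Phi_t\tau_a=\tau_a\Phi_t$.

For the group law, fix a large $\Lambda$ and put $\Psi(v)=\ip{S(t)v^\Lambda,\varphi}$. This is an integrable function of the restriction of $v$ to $(-\Lambda/2,\Lambda/2)$, so it is an $L^1$ limit of local observables with test functions supported there. The restrictions of $S(s)u_0^{\Lambda''}$ and $\Phi_su_0$ to this interval have the same law. It follows that
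\[
\Psi(S(s)u_0^{\Lambda''})\to\Psi(\Phi_su_0)\quad\text{in }L^1\text{ as }\Lambda''\to\infty.
\]
By \eqref{chain} and \eqref{rate}, the two sides are within $O(\Lambda^{-1/592})$ of $\ip{S(t+s)u_0^{\Lambda''},\varphi}$ and $\ip{\Phi_t\Phi_su_0,\varphi}$ respectively. We let first $\Lambda''$ and then $\Lambda$ tend to infinity.

It remains to prove \eqref{weak}. Given a large $\lambda$, choose $\Lambda$ so that $M=\lambda^{1/10}$, and consider $v(s)=S(s)u_0^\Lambda$. Let $U=2\lambda^2(\sigma_\lambda-1)=\lambda(r_++r_-)$, with $r_\pm=m_\pm-\lambda$ computed from $v(s)$. For data in $\OO$, Lemma \ref{law} and approximation by smooth solutions give
\[
\partial_sU=\partial_x\mathcal F,\qquad\mathcal F=2\lambda^2(2v-4\lambda^2)\sigma_\lambda+8\lambda^4.
\]
At times when $v(s)\in\GG$, we eliminate $v\sigma_\lambda$ by \eqref{sig2} and use \eqref{r1}:
\begin{align*}
\mathcal F&=-U''+3\lambda^2\sigma_\lambda(r_+-r_-)^2+3U^2+\frac{U^3}{2\lambda^2}\\
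&=-U''+3Q_\lambda(v)+O(M^3\lambda^{-1/2}).
\end{align*}
At such times $U-v$ is also $O(M^2\lambda^{-1})$ when tested against a fixed test function. The remaining times and data contribute negligibly in $L^1(\PP)$, by \eqref{crude}, Lemma \ref{good} and Gaussian moment bounds. Thus $v$ satisfies \eqref{weak}, without the limit, up to an error $O(\lambda^{-1/5})$ in $L^1(\PP)$.

We now replace $v$ by $u$. For the linear terms this follows from \eqref{rate}. The kernels in \eqref{zdef} can be approximated within $\lambda^{-10}$ in $L^2$ by test functions with bounded support and $C^3$ norm at most $\lambda^C$. Since $\Lambda$ exceeds every power of $\lambda$, \eqref{rate} shows that the values of $z_{\lambda,\pm}(x)$ for $u(s)$ and $v(s)$ differ by $O(\lambda^{-10})$ in $L^1(\PP)$. Their fourth moments are bounded, so they differ by $O(\lambda^{-10/3})$ in $L^2(\PP)$. Hence $Q_\lambda(u(s))-Q_\lambda(v(s))\to0$ in $L^1(\PP)$, locally uniformly in $(s,x)$.
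\end{proof}

\section{Mixing and return to equilibrium}\label{secmix}

From here on we use only Theorem \ref{limit}, its variant \eqref{shift}, and the Galilean symmetry. Constants may depend on the observables.

\begin{proof}[Proof of Theorem \ref{mixing}]
We begin with \eqref{decay}. We may assume that $|t|$ is large, that $\EE G=0$, and that the test functions of $F$ and $G$ are supported in $[-R,R]$. Put $\Lambda=4|t|^{148/75}$, so that $\Lambda^{-1/592}\lesssim|t|^{-1/300}$.

Suppose that $|a|>\Lambda/4$. By \eqref{rate} we may replace $\tau_a\Phi_tu_0$ by $S(t)(\tau_au_0)^{\Lambda/4}$, at a cost $O(|t|^{-1/300})$. The latter is independent of $F(u_0)$, which proves \eqref{decay} in this case.

Now let $|a|\le\Lambda/4$. By \eqref{shift} it suffices to estimate
\[
I=\EE\big[F(u_0^\Lambda)\,G(\tau_aS(t)u_0^\Lambda)\big].
\]
Write $u_0^\Lambda=v+c$, where $v$ has mean zero. The constant $c$ is a centred Gaussian of variance $1/\Lambda$, independent of $v$. By \eqref{gal} and the Lipschitz property,
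\[
I=\EE\big[F(v)\,G(\tau_{a+6ct}S(t)v)\big]+O(\Lambda^{-1/2})=\EE\big[F(v)\,\tilde G(S(t)v)\big]+O(\Lambda^{-1/2}),
\]
where $\tilde G$ is the average of $G\circ\tau_{a+6ct}$ over $c$. Since $S(t)$ preserves the law of $v$,
\[
|I|\lesssim\EE|\tilde G(v)|+\Lambda^{-1/2}\lesssim\EE|\tilde G(u_0^\Lambda)|+\Lambda^{-1/2}.
\]
The variables $G(\tau_bu_0^\Lambda)$ and $G(\tau_{b'}u_0^\Lambda)$ are centred. They are independent unless $b-b'$ is within $2R$ of $\Lambda\ZZ$. If $c'$ is an independent copy of $c$, it follows that
\[
\EE\,\tilde G(u_0^\Lambda)^2\lesssim\operatorname{Prob}\big\{\operatorname{dist}\big(6t(c-c'),\Lambda\ZZ\big)\le2R\big\}\lesssim\frac{\Lambda^{1/2}}{|t|}+\frac1\Lambda\lesssim|t|^{-1/75}.
\]
This proves \eqref{decay}.

We prove \eqref{multi} by induction on $n$, the case $n=0$ being invariance. By density we may take the $F_i$ to be local observables. Consider a sequence of tuples whose gaps tend to infinity. By invariance and after passing to a subsequence, we may assume that $0=t_0<t_1<\dots<t_n$ and that $t_i/t_n\to s_i$. We claim that for each fixed $a\in\RR$,
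\begin{equation}\label{shear}
\EE\prod_iF_i(\Phi_{t_i}u_0)-\EE\prod_iF_i(\tau_{as_i}\Phi_{t_i}u_0)\longrightarrow0.
\end{equation}

Take $\Lambda=t_n^{148/75}$. By \eqref{rate} we may replace $\Phi_{t_i}u_0$ by $S(t_i)u_0^\Lambda$ in both terms. Adding the constant $c=a/(6t_n)$ to $u_0^\Lambda$ changes its law by $O(|c|\Lambda^{1/2})=o(1)$ in total variation. By \eqref{gal} it changes $S(t_i)u_0^\Lambda$ into $c+\tau_{at_i/t_n}S(t_i)u_0^\Lambda$. As $c\to0$ and $t_i/t_n\to s_i$, the claim follows.

Let $\mathcal I=\{i:s_i=0\}$. It contains $0$ but not $n$. For $L\ge1$ put
\[
X=\frac1L\int_0^L\prod_{i\notin\mathcal I}F_i(\tau_{as_i}\Phi_{t_i}u_0)\,da,\qquad P=\prod_{i\notin\mathcal I}\EE F_i.
\]
The induction hypothesis gives $\EE X\to P$ and
\[
\EE X^2\to\frac1{L^2}\int_0^L\!\!\int_0^L\prod_{i\notin\mathcal I}\EE\big[F_i(\tau_{as_i}u_0)F_i(\tau_{a's_i}u_0)\big]\,da\,da'=P^2+O(L^{-1}).
\]
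The last step uses the spatial independence of white noise and $s_i>0$. We average \eqref{shear} over $a\in[0,L]$ and obtain
\[
\limsup\Big|\EE\prod_iF_i(\Phi_{t_i}u_0)-P\,\EE\prod_{i\in\mathcal I}F_i(\Phi_{t_i}u_0)\Big|\lesssim L^{-1/2}.
\]
Now let $L\to\infty$ and apply the induction hypothesis to $\mathcal I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{return}]
The process $F(\Phi_su_0)$ is stationary, continuous in probability and mixing, so Birkhoff's theorem gives the first statement. If the law of $v_0$ has density $\rho$, then
\[
\EE F(\Phi_tv_0)=\EE\big[\rho(u_0)F(\Phi_tu_0)\big].
\]
We approximate $\rho$ in $L^1(\PP)$ by bounded functions and use \eqref{multi}. The last statement follows from the Cameron--Martin theorem.
\end{proof}

\appendix

\section{Periodic Schr\"odinger operators with rough potentials}\label{appA}

For $u\in H^{-1}(\TT)$, the operator $H_u$ on $L^2(\RR)$ is defined by its quadratic form, and the bottom of its spectrum depends continuously on $u$. We use the following facts of Floquet theory, which remain valid for such potentials (see \cite{HM,KT}). If $-\lambda^2$ is below the spectrum, there are positive solutions $\psi_\pm$ of $H_u\psi=-\lambda^2\psi$ which decay at $\pm\infty$. They are unique up to constants. The functions $m_\pm=\mp\psi_\pm'/\psi_\pm$ belong to $L^2(\TT)$ and solve \eqref{miura}. They have the same integral
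\[
\gamma_\lambda(u)=\int_\TT m_\pm\,dx=\lambda\int_\TT\sigma_\lambda\,dx>0,
\]
and $2\cosh\gamma_\lambda$ is Hill's discriminant at $-\lambda^2$. The diagonal Green's function is $g_\lambda=1/(m_++m_-)=w_\lambda/2\lambda$.

Any $m\in L^2(\TT)$ with $m'+m^2=u+\lambda^2$ gives the factorisation
\begin{equation}\label{factor}
\ip{(H_u+\lambda^2)f,f}=\int(f'-mf)^2\,dx.
\end{equation}
Lemma \ref{ricc} with $\lambda=M/2$ therefore shows that periodic elements of $\GG(2M)$ belong to $\OO$. For $\lambda\ge2M$, the solutions of that lemma are periodic and positive, so they coincide with the $m_\pm$ above.

\begin{lem}\label{analytic}
For $\lambda\ge2M$ the maps $u\mapsto\sigma_\lambda$ and $u\mapsto w_\lambda$ are analytic from $\OO$ to $H^1(\TT)$, and the gradient of $\gamma_\lambda$ is $g_\lambda$. The bound \eqref{crude} holds.
\end{lem}
\begin{proof}
The operators $\mp\partial_x+2m_\pm:L^2(\TT)\to H^{-1}(\TT)$ are Fredholm of index zero. They are injective because $\int m_\pm\ne0$. By the inverse function theorem, $m_\pm\in L^2(\TT)$ is analytic in $u$. The identities
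\begin{equation}\label{sigder}
2\lambda\sigma_\lambda'=m_+^2-m_-^2,\qquad\sigma_\lambda'=(m_+-m_-)\sigma_\lambda,\qquad w_\lambda'=(m_--m_+)w_\lambda
\end{equation}
give analyticity of $\sigma_\lambda$ first in $W^{1,1}$ and then in $H^1$, and hence that of $w_\lambda$. They also give $(-\partial_x+2m_-)g_\lambda=1$. Testing the linearisation of \eqref{miura} against $g_\lambda$, we find $\delta\gamma_\lambda=\ip{\delta u,g_\lambda}$.

Let $\lambda\le3\kappa$. Integrating \eqref{miura} over $\TT$ gives
\[
\|m_\pm\|_{L^2(\TT)}^2=\int_\TT u+\lambda^2\Lambda'\le N^C.
\]
By \eqref{miura} and \eqref{sigder} this bounds $u$ in $H^{-1}$, and $\sigma_\lambda$ first in $L^\infty$ and then in $H^1$. For $f\in H^1(\RR)$, the form \eqref{factor} is at least $\|f\|_{L^2}^2$, and
\[
\|m_-f\|_{L^2}^2\le N^C\|f\|_{L^2}\|f\|_{H^1}.
\]
Hence $\|f\|_{H^1}^2\le N^C\ip{(H_u+\lambda^2)f,f}$. Since $g_\lambda(x)$ is the supremum of $f(x)^2/\ip{(H_u+\lambda^2)f,f}$, we obtain $g_\lambda\le N^C$. The bound for $w_\lambda$ now follows from \eqref{sigder}.
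\end{proof}

The following conservation laws are those of \cite{KV}; we include the short derivation.

\begin{lem}\label{law}
Let $u(t)\in\OO$ be smooth, let $\lambda\ge2M$, and suppose that
\[
u_t=-\tfrac12b'''+2(u+\lambda^2)b'+u'b
\]
for a smooth periodic function $b$. Then $\partial_t\sigma_\lambda=(b\sigma_\lambda)'$. For \eqref{KdV} we may take $b=2u-4\lambda^2$. For \eqref{Kflow} and $\lambda\notin\{\kappa_1,\kappa_2,\kappa_3\}$ we may take
\[
b=V-4\sum_j\frac{c_j\kappa_j^4\,w_j}{\kappa_j^2-\lambda^2}.
\]
\end{lem}
\begin{proof}
Let $m$ be $m_-$ or $-m_+$, so that $m'+m^2=u+\lambda^2$. Then $(\partial_x+2m)m_t=u_t$, and a direct calculation gives
\[
(\partial_x+2m)\big(bm-\tfrac12b'\big)'=u_t.
\]
By injectivity, $m_t=(bm-\frac12b')'$. Subtracting the two equations proves the first claim.

The choice of $b$ for KdV is checked by substitution. As a product of two solutions at energy $-\kappa_j^2$, the function $w_j$ satisfies
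\[
-\tfrac12w_j'''+2(u+\kappa_j^2)w_j'+u'w_j=0.
\]
Thus $b=w_j$ corresponds to $u_t=-2(\kappa_j^2-\lambda^2)w_j'$, while $b=1$ corresponds to $u_t=u'$.
\end{proof}

\section{The commuting flow}\label{appB}

\begin{proof}[Proof of Proposition \ref{Kprop}]
In the frame moving with speed $V$, equation \eqref{Kflow} is the ordinary differential equation $v_t=\partial_x\Gamma(v)$ on $\OO$. Its vector field is analytic and bounded, by Lemma \ref{analytic}. The local flow is analytic and commutes with translations, so it preserves smoothness.

By Lemma \ref{law}, smooth solutions of \eqref{KdV} and \eqref{Kflow} conserve $\gamma_\lambda$ for all large $\lambda$. They therefore conserve Hill's discriminant, which is entire in the energy, and with it the spectrum. They also conserve $\int u$. By approximation, all solutions conserve $\int u$ and $\inf\operatorname{spec}H_u$. A solution of \eqref{Kflow} on a finite time interval thus has a limit in $\OO$ at each endpoint and can be continued. So both flows are global and map $\OO$ onto itself.

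Both equations have the form $u_t=\partial_x(\delta\mathcal H/\delta u)$. For \eqref{Kflow} the Hamiltonian is
\[
\mathcal H=\frac V2\int_\TT u^2\,dx+16\sum_jc_j\kappa_j^5\gamma_{\kappa_j}(u),
\]
and it is conserved by KdV. Hence the two vector fields commute. It follows that $K(t)$ takes smooth KdV solutions to smooth KdV solutions, and by uniqueness $K(t)S(s)=S(s)K(t)$. The path $u_s$ therefore follows the difference of the two vector fields. Subtracting the two functions $b$ of Lemma \ref{law} and using $\sum_jc_j=1$, we obtain \eqref{beta}.

It remains to show that $K(t)$ preserves the Gaussian measure $\PP_\TT$ of periodic white noise on $\OO$. Translations preserve it, so we work in the moving frame. Let $\Pi_n$ be the projection onto the Fourier modes of index at most $n$, and consider
\[
v_t=\Pi_n\partial_x\Gamma(\Pi_nv).
\]
This equation leaves $(1-\Pi_n)v$ fixed and is Hamiltonian for $\Pi_nv$. It conserves $\|\Pi_nv\|_{L^2}$, because the $\gamma_{\kappa_j}$ are translation invariant. By Liouville's theorem its flow preserves $\PP_\TT$ wherever it is defined.

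For fixed data in $\OO$ the trajectory of the full equation up to time $t$ is compact. By Gronwall's inequality, the truncated solutions exist up to time $t$ for large $n$ and converge to it. Fatou's lemma gives $\PP_\TT(K(t)^{-1}E)\le\PP_\TT(E)$ for open sets $E\subset\OO$, and hence for all Borel sets. The same inequality for $K(-t)$ gives equality.
\end{proof}

\end{document}
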